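\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\sD}{\mathsf D}
\newcommand{\sym}{\mathrm s}
\newcommand{\avg}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
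\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Mobility edge for the Wegner orbital model at weak coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the Wegner orbital model on the $d$-dimensional torus of side length $L$, with $d\ge2$. Every site carries an $N\times N$ GUE matrix, and neighboring sites are coupled by independent Ginibre matrices of strength $g\le N^{-1/6}$. We show that, up to logarithmic factors, the eigenvectors at distance $\kappa$ inside the spectral edges pass from localized to delocalized when $Ng^2(\kappa+N^{-2/3})$ crosses $1$. Below this threshold they are exponentially localized, uniformly in $L$, and the operator on $\Z^d$ has pure point spectrum. Above it they are completely delocalized, in volumes up to a stretched exponential of the same parameter. For $g=N^{-\gamma}$ with $1/6<\gamma<1/2$, this establishes mobility edges inside the limiting spectrum, at distance $N^{2\gamma-1+\mathrm o(1)}$ from $\pm2$. Both phases are derived from one two-resolvent loop, the squared Hilbert--Schmidt norm of the commutator of the Green's function with a function of position.
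\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Anderson \cite{And} discovered that disorder can confine the eigenstates of a quantum particle on a lattice. In dimensions $d\ge3$, a single disordered Hamiltonian is expected to have localized states near the ends of its spectrum and extended states in the middle. The energies separating them are called \emph{mobility edges}. To find a mobility edge, one has to prove localization and delocalization under matching conditions.

For the Anderson model on $\Z^d$, localization at strong disorder or extreme energies goes back to \cite{FS,AM}; see \cite{AW} for an account. A recent preprint \cite{OAI} obtains an interval of absolutely continuous spectrum at weak disorder for $d\ge3$. These results do not locate the boundary between the phases. That boundary has been found on the Bethe lattice of large degree \cite{AL} and on random regular graphs \cite{LL}, where the tree structure is essential.

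Wegner \cite{Weg79} introduced a lattice model with $N$ orbitals per site, which is also a block version of the random band matrix. Its parameters are $N$ and a hopping strength $g$. Peled, Schenker, Shamis and Sodin \cite{PSSS} proved that the whole spectrum is localized, in every dimension, if $g\le cN^{-1/2}$. In dimension one, the sharp bulk localization length was determined in \cite{YY,ER,Dro}. In higher dimensions, bulk delocalization was proved in \cite{DYYY2,TYY,DYYY3} for volumes that are polynomial in $N$, and exponential lower bounds on the localization length for $d=2$ appear in \cite{LY}.

Less is known near the spectral edges. For $g$ of order one and $d\le2$, Yang and Yin \cite{YYedge} proved delocalization up to a predicted mobility edge; their paper does not treat the localized side, $d\ge3$, or weak coupling. Edge eigenvalue statistics of the orbital model are studied in \cite{LZ}. Both sides of a mobility edge were obtained by Fan, Stone, Yang and Yin \cite{FSYY}, following \cite{SYY}, for a bounded number of Wigner blocks with a deterministic coupling $A$. Their threshold is $\|A\|_{\HS}^2(\kappa+N^{-2/3})\asymp1$, where $\kappa$ is the distance to the spectral edge. The same scale occurs in a mean-field model of Rosenzweig--Porter type \cite{CEH}. Neither model has an extended spatial structure.

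\subsection{Overview of the main results}

We locate the mobility edge of the weakly coupled Wegner orbital model on the torus of side length $L$, in every dimension $d\ge2$. The limiting spectrum is normalized to be $[-2,2]$. The transition is governed by
\begin{equation}\label{sigma}
\sigma(E):=Ng^2\big(\kappa_E+N^{-2/3}\big),\qquad \kappa_E:=\max\{2-|E|,0\}.
\end{equation}
For $g\le N^{-1/6}$, we prove the following.
\begin{itemize}
\item \textbf{Delocalized phase:} If $\sigma(E)\ge(\log NL)^{12}$, then eigenvectors with energy $E$ are spread over all $NL^d$ coordinates, up to a logarithmic factor.
\item \textbf{Localized phase:} If $\sigma(E)\le(\log N)^{-C}$, then eigenvectors with energy $E$ decay exponentially on the scale $(\log N)^2$. This holds for every $L$, and also on $\Z^d$.
\end{itemize}
Thus, for $N^{-1/2}\ll g\ll N^{-1/6}$, there are mobility edges at $\kappa_E\approx(Ng^2)^{-1}$. At this distance from the edge the density of states still follows the semicircle law (Lemma \ref{locallaw}), so the localized phase is not a Lifshitz tail.

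The localization theorem extends the range of \cite{PSSS} from $g\approx N^{-1/2}$ to $g\approx N^{-1/6}$, at the energies where localization persists. The delocalization theorem shows that this set of energies is optimal up to logarithms. It carries the delocalization results of \cite{TYY,DYYY3} for this model from the bulk to the mobility edge.

As in \cite{FSYY}, our proof of localization rests on a two-resolvent estimate. There, a two-resolvent loop gains an extra factor of the density once the observable in it is recentered so as not to shift the energy levels. We consider similar loops for the commutators of the Hamiltonian with functions of position, which shift no level at all. The resulting loops carry the geometry of the lattice and control both phases.

The results have three limitations. We do not analyze the logarithmic window around $\sigma(E)=1$. Delocalization is proved for $\log NL\le\sigma(E)^{1/12}$, so we make no claim about absolutely continuous spectrum on $\Z^d$. Finally, we only consider complex Gaussian entries and $g\le N^{-1/6}$.

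\subsection*{Organization of the remaining text}
Section \ref{sec:main} states the results and a local law used in both phases. Section \ref{sec:deloc} proves delocalization and the local law. Section \ref{sec:loc} proves localization. Appendix \ref{sec:app} contains three elementary lemmas.

\subsection*{Notations}
The constants $C,c>0$ depend only on $d$ and may change between occurrences. We assume throughout that $N$ is larger than a constant depending on $d$. We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm, and $\|\cdot\|_\infty$ for the maximum norm of a vector and the operator norm it induces. The symmetric part of a real matrix $M$ is $M^\sym$.

\section{Main results}\label{sec:main}

\subsection{The model and main results}

Let $\Lambda=(\Z/L\Z)^d$ and $n=L^d$. We write $|a-b|$ for the periodic $\ell^\infty$-distance and $a\sim b$ for nearest neighbors. A vector $\psi\in\C^\Lambda\otimes\C^N$ has components $\psi(a)\in\C^N$, and a matrix $X$ on this space has $N\times N$ blocks $X_{ab}$. Let $\Pi_a$ be the projection onto site $a$, and put $\avg X_a=N^{-1}\tr X_{aa}$. A function $f$ on $\Lambda$ is identified with the matrix $\sum_af_a\Pi_a$.

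\begin{assumption}\label{ass}
Let $d\ge2$, $L\ge3$ and $0<g\le N^{-1/6}$, and set
\[
S_{ab}=(1-2dg^2)\mathbf 1_{a=b}+g^2\mathbf 1_{a\sim b}.
\]
The matrix $H$ is Hermitian, and its entries are independent up to this symmetry. The entries of $H_{ab}$ are centered Gaussian variables of variance $S_{ab}/N$. They are real on the diagonal of $H$ and circularly symmetric complex elsewhere.
\end{assumption}

Let $\lambda_k$ and $\psi_k$ be the eigenvalues and unit eigenvectors of $H$. The eigenvalues are almost surely simple. Put $\varphi=\log(NL)$ and recall \eqref{sigma}.

\begin{theorem}[Delocalized regime]\label{deloc}
Under Assumption \ref{ass}, with probability at least $1-e^{-c\varphi^2}$, every eigenvector with $\sigma(\lambda_k)\ge\varphi^{12}$ satisfies
\begin{equation}\label{delocbound}
\max_{a\in\Lambda}\|\psi_k(a)\|^2\le\frac{\varphi^5}{L^d},\qquad \|\psi_k\|_\infty^2\le\frac{\varphi^7}{NL^d}.
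\end{equation}
\end{theorem}

\begin{theorem}[Localized regime]\label{loc}
There is a constant $C_1=C_1(d)$ such that the following statements hold under Assumption \ref{ass}, with $\cI=\{E\in\R:\sigma(E)\le(\log N)^{-C_1}\}$.
\begin{enumerate}
\item For every bounded Borel set $I\subset\cI$ and all $x,y\in\Lambda$,
\begin{equation}\label{correlator}
\E\sum_{k:\lambda_k\in I}\|\psi_k(x)\|\,\|\psi_k(y)\|\le N^3|I|\exp\Big(-\frac{c|x-y|}{(\log N)^2}\Big).
\end{equation}
\item With probability at least $1-e^{-c\varphi^2}$, every eigenvector with $\lambda_k\in\cI$ has a center $x_k\in\Lambda$ such that
\[
\|\psi_k(y)\|\le\exp\Big(\varphi^2-\frac{c|y-x_k|}{(\log N)^2}\Big)\quad\text{for all }y\in\Lambda.
\]
\item The operator defined in the same way on $\Z^d$ almost surely has pure point spectrum in $\cI$.
\end{enumerate}
\end{theorem}

Substituting $g=N^{-\gamma}$ in the two theorems gives the following.

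\begin{corollary}[Mobility edge]
Fix $\gamma\in(1/6,1/2)$ and $\epsilon>0$. Let $g=N^{-\gamma}$ and $N^\epsilon\le L\le\exp(N^{\epsilon/13})$. For $N\ge N_0(d,\gamma,\epsilon)$, both statements below hold with probability at least $1-e^{-c\varphi^2}$.
\begin{itemize}
\item Every eigenvector with $|\lambda_k|\le2-N^{2\gamma-1+\epsilon}$ satisfies \eqref{delocbound}.
\item Every eigenvector with $|\lambda_k|\ge2-N^{2\gamma-1-\epsilon}$ has all but $e^{-\varphi^2}$ of its $\ell^2$-mass within distance $\varphi^5$ of one site.
\end{itemize}
\end{corollary}

\subsection{Local law of Green's function}

For $z=E+\ii\eta$ with $\eta>0$, let $m=m(z)$ be the solution of $z+m=-1/m$ with $\im m>0$. Define
\begin{equation}\label{params}
\rho=\im m,\qquad \mu=\eta/\rho,\qquad Q=I-S,\qquad R=\big[(\mu+Q)^{-1}\big]_{00}.
\end{equation}
Here $Q$ is $g^2$ times the graph Laplacian, so $R$ is an effective resistance of the torus with a leak of strength $\mu$ at every site.

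\begin{definition}[Characteristic flow]
Let $H_t$, $0\le t\le1$, be the matrix Brownian motion with $H_0=0$ and $H_1=H$. Set
\[
z_t=z+(1-t)m,\qquad \tau_t=\mu+1-t,\qquad \eta_t=\im z_t=\rho\tau_t,\qquad G_t=(H_t-z_t)^{-1},
\]
and
\[
\delta_a(t)=\avg{G_t}_a-m,\qquad T_{ab}(t)=N^{-1}\|(G_t)_{ab}\|_{\HS}^2 .
\]
Thus $G_0=mI$ and $G_1=G(z):=(H-z)^{-1}$. We usually omit $t$ from $G,\delta,T$ and $\tau$.
\end{definition}

\begin{lemma}[Local law]\label{locallaw}
Under Assumption \ref{ass}, let $|E|\le5$ and $0<\eta\le1$. Suppose that $u$ satisfies
\begin{equation}\label{hyp}
u\ge\log(Nn/\eta),\qquad N\rho^2\ge u^{10}R.
\end{equation}
Then, with probability at least $1-e^{-cu^2}$, for all $t\in[0,1]$ and $a,b\in\Lambda$,
\[
|\delta_a|\le u^{-5}\rho,\qquad \|G_{ab}\|\le u^3R/\rho,\qquad T_{ab}\le30R .
\]
\end{lemma}

\subsection{Preliminaries}

Write $H_t=\sum_\alpha\xi_\alpha(t)B_\alpha$, where the $\xi_\alpha$ are independent standard real Brownian motions, one for each real coordinate of $H$, and the $B_\alpha$ are deterministic Hermitian matrices. For every matrix $X$,
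\begin{equation}\label{basis}
\sum_\alpha B_\alpha XB_\alpha=\sum_{a,b}S_{ab}\avg X_b\,\Pi_a,\qquad
\sum_\alpha|\tr XB_\alpha|^2=\frac1N\sum_{a,b}S_{ab}\|X_{ab}\|_{\HS}^2 .
\end{equation}
In particular,
\begin{equation}\label{basis2}
\sum_\alpha|\tr XB_\alpha|^2\le N^{-1}\|X\|_{\HS}^2,\qquad \sum_\alpha\|XB_\alpha X\|_{\HS}^2\le N^{-1}\|X\|_{\HS}^4 .
\end{equation}
Let $\partial_\alpha$ denote the derivative in the direction $B_\alpha$. It\^o's formula and \eqref{basis} give
\begin{align}
\dd G&=-\sum_\alpha GB_\alpha G\,\dd\xi_\alpha+G(S\delta)G\,\dd t,\label{dG}\\
\dd T_{ab}&=\sum_\alpha\partial_\alpha T_{ab}\,\dd\xi_\alpha+(TST)_{ab}\,\dd t+J_{ab}\,\dd t,\qquad
J_{ab}:=\frac2N\re\tr\big[(G_{ab})^*(G(S\delta)G)_{ab}\big].\label{dT}
\end{align}
Flows of this kind were used for Wigner matrices in \cite{vSW} and for band matrices in \cite{DY,YY}.

Ward's identity $\eta_tGG^*=\eta_tG^*G=\im G$ yields
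\begin{equation}\label{ward}
r_a:=\sum_bT_{ab}=\sum_bT_{ba}=\frac1\tau\Big(1+\frac{\im\delta_a}\rho\Big),\qquad
\|\Pi_aG\|^2=\|G\Pi_a\|^2\le\frac{\|G_{aa}\|}{\eta_t}.
\end{equation}
Since $\mu\ge\eta$, the first condition in \eqref{hyp} implies
\begin{equation}\label{integrals}
\int_0^1\frac{\dd t}{\tau_t}\le u,\qquad\text{and we always have}\qquad\int_0^1\frac{\mu\,\dd t}{\tau_t^2}\le1 .
\end{equation}
We also use the standard bound for the norm of a Gaussian matrix,
\begin{equation}\label{norm}
\P\big(\|H_{ab}\|>S_{ab}^{1/2}(2+y)\big)\le e^{-cNy^2},\qquad y\ge1/2 .
\end{equation}

\subsection{Proof ideas}

The hopping moves all levels near the edge by an amount of order $g^2$. This can be far larger than the level spacing $(N\rho)^{-1}$ of one block, even when $Ng^2\rho^2\ll1$. Such a common shift does not mix eigenvectors. In \cite{FSYY} it is subtracted from the coupling, and the two-resolvent loop of the remainder has size $\|A\|_{\HS}^2\rho^2$.

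For a real function $f$ on $\Lambda$, the observable $[H,f]$ consists only of hopping terms and has expectation zero in every eigenvector. It is therefore already centered. Its loop is
\begin{equation}\label{loop}
\tr\big(\im G\,[H,f]\,\im G\,[H,f]^*\big)=\eta^2\|[G,f]\|_{\HS}^2=N\eta^2\sum_{a,b}T_{ab}(f_a-f_b)^2 ,
\end{equation}
where $G=G(z)$. For slowly varying $f$, one expects it to be of order $Ng^2\rho^2\sum_{a\sim b}(f_a-f_b)^2$.

\medskip
\noindent\textbf{Delocalized regime.}
The right side of \eqref{loop} is the Dirichlet form of a random electrical network, as in the scattering theory of conductance \cite{But}. We add the hopping that the flow has not yet revealed, and consider a resistance-type energy $\cK$ of the combined network. It dominates $T_{ab}$. Its main drift factorizes and has the right sign, up to an integrable term. Because of the commutator structure, the errors are controlled by $\cK$ itself. No estimate of longer loops is needed.

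\medskip
\noindent\textbf{Localized regime.}
We bound an exponential version of \eqref{loop} in a box of logarithmic size, with $\eta$ slightly above the level spacing. This shows that $\eta G(z)$ nearly commutes with exponential weights. We then run the Combes--Thomas argument \cite{CT} for $(H-E)G(z)$, whose hopping has size $g\rho\sqrt N$, in place of $H-E$. A Wegner estimate proportional to $\rho$ supplies the required gap. A finite-volume criterion extends the decay to all distances.

\section{Delocalized phase}\label{sec:deloc}

\subsection{Proof of Theorem \ref{deloc}}

Fix $E$ with $\sigma(E)\ge\varphi^{12}$ and write $\kappa=\kappa_E$. Since $N^{1/3}g^2\le1$, we have $Ng^2\kappa\ge\varphi^{12}/2$ and $\kappa\ge g^4$. Take
\[
\eta=g^2\sqrt\kappa/n,\qquad u=2d\varphi .
\]
Then $(Nn)^{-1}\le\eta\le\min\{\kappa,1\}$. By Lemma \ref{determ},
\[
\rho\asymp\sqrt\kappa,\qquad \mu\asymp g^2/n,\qquad R\le C\varphi g^{-2}.
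\]
Hence $N\rho^2/R\ge c\varphi^{11}$, and \eqref{hyp} holds.

If $|\lambda_k-E|\le\eta$, then $\im G(z)_{aa}\ge(2\eta)^{-1}\psi_k(a)\psi_k(a)^*$. On the event of Lemma \ref{locallaw}, it follows that
\[
\|\psi_k(a)\|^2\le2\eta\|G(z)_{aa}\|\le2u^3\mu R\le C\varphi^4/n .
\]
A union bound over a grid of energies with mesh $(Nn)^{-1}$ proves the first bound in \eqref{delocbound}.

The law of $H$ is unchanged if we conjugate it by $\bigoplus_aU_a$, where the $U_a$ are independent Haar unitaries. A uniform unit vector $v\in\C^N$ satisfies $\P(|v_1|^2>\varphi^2/N)\le e^{-\varphi^2/2}$. A union bound over all eigenvectors and coordinates gives the second bound. \qed

\subsection{Proof of Lemma \ref{locallaw}}

For a real matrix $M$ and a real vector $h$ indexed by $\Lambda$, let
\[
\sD_M(h)=\frac12\sum_{a,b}M_{ab}(h_a-h_b)^2 .
\]
If all row and column sums of $M$ equal $\theta$, then $\sD_M(h)=\avg{h,(\theta-M)h}$. Note that $1/2\le S\le1$ and $S^{-1}-I\ge Q$ as quadratic forms.

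\begin{definition}
Let $\cE=\cE_t$ be the positive definite symmetric matrix with quadratic form
\begin{equation}\label{defE}
\avg{h,\cE h}=\tau^2\sD_T(h)+\tau\avg{h,(S^{-1}-I)h}+\mu\|h\|^2 ,
\end{equation}
and let $P=\tau T^\sym$. A \emph{source} is the indicator function $f$ of a set of one or two sites. Its \emph{energy} is
\[
\cK_t(f)=\avg{f,Tf}+\avg{Pf,\cE^{-1}Pf}.
\]
\end{definition}

Both terms are nonnegative, so $T_{ab}\le\cK_t(\mathbf 1_{\{a,b\}})$. At $t=0$, we have $T=(1+\mu)^{-1}I$, $P=I$ and $\cE\ge\mu+Q$. Since $R\ge(1+\mu)^{-1}\ge c$ by Lemma \ref{determ},
\begin{equation}\label{K0}
\cK_0(f)\le2R+4R=6R .
\end{equation}

Put $\e=u^{-5}$ and $q=u^3R/\rho$. Let $\zeta$ be the first time at which equality occurs in one of
\begin{equation}\label{stop}
\|\delta\|_\infty\le\e\rho,\qquad \max_{a,b}\|G_{ab}\|\le q,\qquad \max_f\cK_t(f)\le30R ,
\end{equation}
and let $\zeta=1$ if there is no such time. All three inequalities are strict at $t=0$. The next two lemmas are proved in Sections \ref{sec:energy} and \ref{sec:sce}.

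\begin{lemma}\label{energy}
In the setting of Lemma \ref{locallaw}, with probability at least $1-e^{-cu^2}$, we have $\cK_t(f)\le22R$ for all $t\le\zeta$ and all sources $f$.
\end{lemma}

\begin{lemma}\label{sce}
In the setting of Lemma \ref{locallaw}, define
\[
\cD_x(t)=1+\Big(z_t+t\sum_bS_{xb}\avg G_b\Big)\avg G_x .
\]
With probability at least $1-e^{-cu^2}$, we have $\|\cD(t)\|_\infty\le Cu^2R/N$ at every $t\in[0,1]$ for which $\max_{a,b}T_{ab}(t)\le30R$.
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{locallaw}]
By continuity, it suffices to show that the inequalities \eqref{stop} are strict on $[0,\zeta]$ with the stated probability. Lemma \ref{energy} does this for the third one.

For the first one, the identity $z_t+tm=-1/m$ gives
\[
(1-tm^2)\delta_x=-m\cD_x-tm^2(Q\delta)_x+tm\,\delta_x(S\delta)_x .
\]
Therefore, for $t\le\zeta$,
\begin{equation}\label{stab}
\big(|1-tm^2|-4dg^2-\e\rho\big)\|\delta\|_\infty\le\|\cD\|_\infty .
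\end{equation}
By \eqref{hyp}, Lemma \ref{determ} and $N\le g^{-6}$, we have $u^{10}\le g^{-6}\rho^2(\mu+2dg^2)$. This forces $g^2\le Cu^{-3}(\rho+\mu)$. Since $|1-tm^2|\ge\max\{\rho,\mu/49\}$, the coefficient in \eqref{stab} is at least $\rho/2$. Lemma \ref{sce} now gives
\[
\|\delta\|_\infty\le\frac{Cu^2R}{N\rho}\le Cu^{-8}\rho<\e\rho .
\]

For the second one, consider the $(a,b)$ block of \eqref{dG}. By \eqref{ward}, its drift has norm at most $\e\rho q/\eta_t=\e q/\tau$, which integrates to at most $\e uq$. Its noise coefficients $A_\alpha=(GB_\alpha G)_{ab}$ satisfy
\[
\sum_\alpha A_\alpha A_\alpha^*=\sum_x(ST)_{xb}\,G_{ax}(G_{ax})^*\le\frac{30Rq}{\eta_t},
\]
and the same bound holds for $\sum_\alpha A_\alpha^*A_\alpha$. The integral of the right side is at most $30Rqu/\rho=30q^2/u^2$. By Lemma \ref{mart}, the stopped martingale has norm at most $q/4$, except with probability $2Ne^{-cu^2}$. Finally, $\|G_0\|\le1\le q/4$. Hence $\|G_{ab}\|<q$ on $[0,\zeta]$. The union bound over $a,b$ is harmless because $Nn\le e^u$.
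\end{proof}

\subsection{Proof of Lemma \ref{energy}}\label{sec:energy}

All estimates in this subsection are for $t\le\zeta$. In particular, $r_a\le2/\tau$ and $T_{ab}\le30R$. Fix a source $f$ and put $h=\cE^{-1}Pf$. Then
\begin{equation}\label{henergy}
\tau^2\sD_T(h)+\tau\sD_S(h)+\mu\|h\|^2\le\avg{h,\cE h}\le\cK_t(f)\le30R .
\end{equation}

\medskip
\noindent\emph{Step 1: the inverse of $\cE$.}
Write $\cE=\tau(U^{-1}-P)$, where
\[
U^{-1}=(1+\mu/\tau)I+\operatorname{diag}(\tau r_a-1)+(S^{-1}-I).
\]
The last two terms are symmetric, and their sum has $\|\cdot\|_\infty$-norm at most $\e+Cg^2\le1/2$. Thus $\|U\|\le\|U\|_\infty\le2$. Also $\|P\|\le2$.

The matrix $\Gamma=P\cE^{-1}P$ is positive semidefinite, and $\Gamma_{aa}\le\cK_t(\mathbf 1_a)\le30R$. So all its entries are bounded by $30R$. The resolvent identity gives
\[
h=U(T^\sym f+\Gamma f),\qquad \cE^{-1}=\tau^{-1}(U+UPU)+U\Gamma U .
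\]
Decomposing $U\Gamma U=\sum_k\phi_k\phi_k^\top$ with real vectors $\phi_k$, we obtain
\begin{equation}\label{Einv}
\|h\|_\infty\le CR,\qquad \cE^{-1}\le\frac{10}\tau I+\sum_k\phi_k\phi_k^\top,\qquad \max_a\sum_k\phi_k(a)^2\le CR .
\end{equation}

\medskip
\noindent\emph{Step 2: three variance bounds.}
For a real array $w=(w_{ab})$, define
\[
T[w]=\sum_{a,b}w_{ab}T_{ab},\qquad V[w]=\sum_\alpha\Big(\sum_{a,b}w_{ab}\,\partial_\alpha T_{ab}\Big)^2 .
\]
Note that $V^{1/2}$ is a seminorm. With $w^2$ denoting the entrywise square, we claim that
\begin{align}
V[w]&\le4u^{-4}R^{-1}\tau^{-3}\,T[w^2]&&\text{for every $w$},\label{V1}\\
V[w]&\le4u^{-4}\tau^{-2}\,T[w^2]&&\text{if $w$ is supported on one row or one column},\label{V2}\\
V[w]&\le4u^{-4}R\,(TST)_{ab}&&\text{if $w$ is the indicator of the entry $(a,b)$}.\label{V3}
\end{align}
Let $X$ have blocks $w_{ab}G_{ab}$, so that $\|X\|_{\HS}^2=NT[w^2]$. By \eqref{basis},
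\[
V[w]\le\frac4{N^3}\sum_{x,y}S_{xy}\|\Pi_xGX^*G\Pi_y\|_{\HS}^2 .
\]
By \eqref{ward}, the double sum is at most $(q/\eta_t)\|X^*G\|_{\HS}^2\le q\eta_t^{-3}\|X\|_{\HS}^2$. If $X=\Pi_aX$, a second use of \eqref{ward} improves this to $q^2\eta_t^{-2}\|X\|_{\HS}^2$. The case of one column is symmetric. For a single entry, the double sum is at most
\[
q^2\sum_{x,y}S_{xy}\|G_{xb}\|_{\HS}^2\|G_{ay}\|_{\HS}^2=q^2N^2(TST)_{ab}.
\]
The three claims follow, since \eqref{hyp} gives
\[
\frac q{N^2\rho^3}\le\frac{u^{-17}}R,\qquad \frac{q^2}{N^2\rho^2}\le u^{-14},\qquad \frac{q^2}N\le u^{-4}R .
\]

\medskip
\noindent\emph{Step 3: It\^o's formula.}
We regard $\cK_t(f)$ as a smooth function of $(t,T)$. It is the maximum over $h'\in\R^\Lambda$ of
\[
\Psi(t,T,h')=\avg{f,Tf}+2\avg{Pf,h'}-\avg{h',\cE h'},
\]
and the maximum is attained at $h$. Its first derivatives are therefore those of $\Psi$ with $h$ held fixed. The coefficient of $T_{ab}$ in $\Psi$ is
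\begin{equation}\label{defw}
w_{ab}=f_af_b+\tau(f_ah_b+h_af_b)-\tfrac12\tau^2(h_a-h_b)^2 .
\end{equation}
Both $P$ and $\cE$ are affine in $T$. Under variations $P',\cE'$, the second-order Taylor term of $\avg{Pf,\cE^{-1}Pf}$ is $\avg{v,\cE^{-1}v}$, with $v=P'f-\cE'h$. Thus \eqref{dT} gives
\begin{equation}\label{dK}
\dd\cK_t(f)=(I_1+I_2+I_3)\,\dd t+\dd\mathfrak m_t,
\end{equation}
where $\mathfrak m$ is a martingale with $\dd[\mathfrak m]_t=V[w]\,\dd t$, and
\[
I_1=\partial_t\Psi+\sum_{a,b}w_{ab}(TST)_{ab},\qquad I_2=\sum_{a,b}w_{ab}J_{ab},\qquad I_3=\sum_\alpha\avg{v_\alpha,\cE^{-1}v_\alpha},
\]
with $v_\alpha=(\partial_\alpha P)f-(\partial_\alpha\cE)h$.

\medskip
\noindent\emph{Step 4: the main drift.}
Since $\partial_t\tau=-1$,
\begin{align*}
I_1={}&\avg{f,TSTf}-\avg{f,Th}-\avg{h,Tf}+2\tau\sD_T(h)+\avg{h,(S^{-1}-I)h}\\
&+\tau\avg{f,TSTh}+\tau\avg{h,TSTf}-\tau^2\sD_{TST}(h).
\end{align*}
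Let $\widehat T=T-\operatorname{diag}(r_a-\tau^{-1})$. Its row and column sums equal $\tau^{-1}$, and the diagonal correction is at most $\e/\tau$. In the second line above, replace the three occurrences of $TST$ by $TS\widehat T$, $\widehat TST$ and $\widehat TS\widehat T$, respectively. Call the result $\widehat I_1$.

Each of the first two replacements costs at most $C\e\|h\|_\infty/\tau$. For the third, we have entrywise
\[
|\widehat TS\widehat T-TST|\le\frac\e\tau(ST+TS)+\frac{\e^2}{\tau^2}S .
\]
The inequality $(h_a-h_b)^2\le2(h_a-h_x)^2+2(h_x-h_b)^2$ bounds both $\sD_{ST}(h)$ and $\sD_{TS}(h)$ by $4\tau^{-1}\sD_S(h)+2\sD_T(h)$. By \eqref{henergy} and \eqref{Einv}, we conclude that $|I_1-\widehat I_1|\le C\e R/\tau$.

Now put $M=S^{-1}-\tau\widehat T$. We have
\[
\sD_T(h)=\avg{h,(\tau^{-1}-\widehat T)h},\qquad \sD_{\widehat TS\widehat T}(h)=\avg{h,(\tau^{-2}-\widehat TS\widehat T)h}.
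\]
With these identities, $\widehat I_1$ factorizes:
\[
\widehat I_1=\avg{f,TSTf}-\avg{f,TSMh}-\avg{h,MSTf}+\avg{h,MSMh}
=\big\langle T^\top f-M^\top h,\ S(Tf-Mh)\big\rangle .
\]
Since $0\le S\le1$, we have $\avg{v,Sv'}\le\|(v+v')/2\|^2$ for real vectors $v,v'$. Hence $\widehat I_1\le\|T^\sym f-M^\sym h\|^2$. But $\cE=\tau M^\sym+\mu$ and $\cE h=\tau T^\sym f$, so $T^\sym f-M^\sym h=\mu h/\tau$. Using \eqref{henergy} once more, we obtain
\begin{equation}\label{I1}
I_1\le\frac\mu{\tau^2}\cK_t(f)+\frac{C\e R}\tau .
\end{equation}

\medskip
\noindent\emph{Step 5: the term $I_2$.}
The matrix $S\delta$ has norm at most $\e\rho$ and commutes with $h$. Also, $\|fGf\|\le2q$ and $\|fG\|_{\HS}^2=\|Gf\|_{\HS}^2\le4N/\tau$. The first two parts of \eqref{defw} therefore contribute at most
\[
\frac2N\|fGf\|\,\|fG\|_{\HS}^2\,\e\rho+\frac{4\tau}N\|h\|_\infty\|fG\|_{\HS}^2\frac{\e\rho}{\eta_t}\le\frac{C\e u^3R}\tau .
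\]
For the third part, use $[h,G(S\delta)G]=[h,G](S\delta)G+G(S\delta)[h,G]$. Its contribution is at most
\[
\frac{\tau^2}N\big|\tr\big([h,G]^*[h,G(S\delta)G]\big)\big|\le\frac{2\e\tau}N\|[h,G]\|_{\HS}^2=4\e\tau\sD_T(h)\le\frac{C\e R}\tau .
\]
Thus
\begin{equation}\label{I2}
|I_2|\le Cu^{-2}R/\tau .
\end{equation}

\medskip
\noindent\emph{Step 6: the term $I_3$ and the martingale.}
For a real vector $\phi$, we have $\sum_\alpha\avg{v_\alpha,\phi}^2=V[w'_\phi-w''_\phi]$, where
\[
(w'_\phi)_{ab}=\tfrac12\tau(f_a\phi_b+\phi_af_b),\qquad (w''_\phi)_{ab}=\tfrac12\tau^2(h_a-h_b)(\phi_a-\phi_b).
\]
By \eqref{Einv},
\[
I_3\le\frac{20}\tau\sum_x\big(V[w'_{\mathbf 1_x}]+V[w''_{\mathbf 1_x}]\big)+2\sum_k\big(V[w'_{\phi_k}]+V[w''_{\phi_k}]\big).
\]
The array $w'_{\mathbf 1_x}$ has at most four nonzero entries, and the row and column sums of $TST$ are at most $4/\tau^2$. The array $w''_{\mathbf 1_x}$ is supported on row $x$ and column $x$. So \eqref{V3}, \eqref{V2} and \eqref{henergy} give
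\[
\sum_xV[w'_{\mathbf 1_x}]\le Cu^{-4}R,\qquad \sum_xV[w''_{\mathbf 1_x}]\le Cu^{-4}\tau^2\sD_T(h)\le Cu^{-4}R .
\]
The array $w'_\phi$ is a sum of at most four arrays, each supported on one row or one column. So \eqref{V2}, \eqref{V1} and the last bound in \eqref{Einv} give
\[
\sum_kV[w'_{\phi_k}]\le Cu^{-4}R\max_ar_a\le\frac{Cu^{-4}R}\tau,\qquad
\sum_kV[w''_{\phi_k}]\le Cu^{-4}\tau\sD_T(h)\le\frac{Cu^{-4}R}\tau .
\]
Hence
\begin{equation}\label{I3}
I_3\le Cu^{-4}R/\tau .
\end{equation}

Next, $w=ff^\top+2w'_h-w''_h$. For the first term, use \eqref{V3} and $(TST)_{ab}\le CR/\tau$. For the other two, repeat the estimates for $\phi_k$ with $h_a^2\le CR^2$ in place of $\sum_k\phi_k(a)^2\le CR$. This gives $V[w]\le Cu^{-4}R^2/\tau$. By \eqref{integrals} and Lemma \ref{mart}, we have $\sup_{t\le\zeta}|\mathfrak m_t|\le R$, except with probability $2e^{-cu^3}$.

On this event, we combine \eqref{dK}--\eqref{I3} with \eqref{K0} and \eqref{integrals} to get
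\[
\cK_t(f)\le8R+\int_0^t\frac\mu{\tau_s^2}\cK_s(f)\,\dd s,\qquad t\le\zeta .
\]
Gr\"onwall's inequality gives $\cK_t(f)\le8eR\le22R$. A union bound over the at most $n^2$ sources completes the proof. \qed

\subsection{Proof of Lemma \ref{sce}}\label{sec:sce}

First fix $t$ and $x$, and write $H_t=\sqrt t\sum_\alpha\xi_\alpha B_\alpha$ with standard Gaussian variables $\xi_\alpha$. Let $\cN$ consist of $x$ and its neighbors, and let $G_\cN$ be the compression of $G$ to $\cN$. Condition on all $\xi_\alpha$ with $\Pi_xB_\alpha=0$. For the remaining indices, $B_\alpha$ is supported in $\cN\times\cN$, so
\[
\partial G_\cN/\partial\xi_\alpha=-\sqrt t\,G_\cN B_\alpha G_\cN .
\]
Let $\chi$ be a smooth function that equals $1$ on $[0,2]$ and $0$ on $[3,\infty)$. Define a vector field in the remaining variables by
\[
X_\alpha=\sqrt t\;\chi\Big(\frac{\|G_\cN\|_{\HS}^2}{60|\cN|^2NR}\Big)\tr(\Pi_xB_\alpha G_\cN).
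\]
The map $Z\mapsto\chi(\|Z\|_{\HS}^2/(60|\cN|^2NR))Z$ has derivative bounded by $C$ in the Hilbert--Schmidt metric, and it vanishes unless $\|Z\|_{\HS}^2\le CNR$. By \eqref{basis2} and $R\ge c$, we have everywhere
\[
\|X\|^2\le CR\le CR^2,\qquad \|DX\|_{\HS}^2\le CR^2 .
\]

On the event $\max_{a,b}T_{ab}\le60R$, the cutoff is locally equal to $1$. There \eqref{basis} gives
\[
\sum_\alpha\Big(\xi_\alpha X_\alpha-\frac{\partial X_\alpha}{\partial\xi_\alpha}\Big)=\tr(\Pi_xH_tG)+t\sum_\alpha\tr(\Pi_xB_\alpha GB_\alpha G)=N\cD_x .
\]
Apply Lemma \ref{div}(2) to $\pm\re X/(CR)$ and $\pm\im X/(CR)$. By Markov's inequality,
\begin{equation}\label{fixedt}
\P\Big(\max_{a,b}T_{ab}(t)\le60R,\ |\cD_x(t)|>Cu^2R/N\Big)\le Ce^{-u^2}.
\end{equation}

Take a union bound in \eqref{fixedt} over $x$ and over a time grid of mesh $e^{-30u}$. Except with probability $e^{-u^2}$, every $\xi_\alpha(\cdot)$ oscillates by at most $e^{-14u}$ on each grid interval. Since $Nn/\eta\le e^u$, the resolvent then oscillates by at most $Ce^{-11u}$ in norm, while $T_{ab}$ and $\cD_x$ oscillate by at most $Ce^{-10u}$. This is negligible compared with $R/N\ge ce^{-u}$, so the bound extends to all $t$. \qed

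\section{Localized phase}\label{sec:loc}

Throughout this section,
\[
\ell=\lceil(\log N)^2\rceil,\qquad s=1/\log N .
\]
For each fixed real $E$, the resolvent $G(E)=(H-E)^{-1}$ exists almost surely. The main step is the following estimate in a small volume.

\begin{lemma}\label{initial}
Consider the model on the torus of side length $2\ell+1$, and let $\partial=\{a:|a|=\ell\}$. If $C_1$ is large enough, then for every $E\in\cI$,
\[
\P\big(\|G(E)_{0,\partial}\|>N^2e^{-\ell}\big)\le\ell^{-5d}.
\]
\end{lemma}

\subsection{Proof of Theorem \ref{loc}}

We use a finite-volume criterion of the type introduced in \cite{ASFH}, with the resampling device of \cite{AENSS}.

\medskip
\noindent\emph{Step 1: an a priori bound.}
Let $\Omega\subset\Lambda$ with $|\Omega|\le N$, and condition on the entries of $H$ outside $\Omega\times\Omega$. By the Schur complement formula, $G(E)_{\Omega\Omega}=(H_{\Omega\Omega}-Y)^{-1}$ with a fixed Hermitian matrix $Y$. The diagonal entries of $H$ have densities bounded by $\sqrt N$. Wegner's estimate \cite{Weg81} therefore gives $\P(\|G(E)_{\Omega\Omega}\|>y)\le CN^{3/2}|\Omega|/y$. Since $N^s=e$, we get, under the same conditioning,
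\begin{equation}\label{apriori}
\E\|G(E)_{\Omega\Omega}\|^{s'}\le C\qquad\text{for }0<s'\le8s .
\end{equation}
In particular, $\E\|G(E)_{xy}\|^s\le C$ for all $x,y$.

\medskip
\noindent\emph{Step 2: decay of fractional moments.}
Fix $E\in\cI$ and write $G=G(E)$. Suppose that $|x-y|\ge\ell+2$, which implies $L\ge2\ell+4$. Let $\Omega\subset\Omega'$ be the cubes of radii $\ell$ and $\ell+1$ around $x$, and let $\partial=\{a:|a-x|=\ell\}$.

Let $W$ consist of new independent hopping blocks joining opposite faces of $\Omega$, so that $H^\circ=H_{\Omega\Omega}+W$ is the model of Lemma \ref{initial}. Put $G^\circ=(H^\circ-E)^{-1}$. Since $y\notin\Omega$,
\[
(H^\circ-E)G_{\Omega y}=WG_{\Omega y}-H_{\Omega,\Omega'\setminus\Omega}\,G_{\Omega'\setminus\Omega,y}.
\]
The right side is supported on $\partial$. Therefore
\[
\|G_{xy}\|\le\|G^\circ_{x,\partial}\|\,\big(\|W\|+\|H_{\Omega'\Omega'}\|\big)\,\|G_{\Omega'y}\| .
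\]

Let $\widetilde H$ agree with $H$ outside $\Omega'\times\Omega'$. Inside, let it be an independent sample conditioned to have norm at most $3$. By \eqref{norm}, the conditioning event has probability at least $1/2$. Thus $\widetilde G=(\widetilde H-E)^{-1}$ satisfies $\E\|\widetilde G_{ay}\|^s\le2\E\|G_{ay}\|^s$ for every $a$. The identity $G=\widetilde G+G(\widetilde H-H)\widetilde G$ gives
\[
\|G_{xy}\|\le\|G^\circ_{x,\partial}\|\;\Xi\;\|\widetilde G_{\Omega'y}\|,\qquad
\Xi:=\big(\|W\|+\|H_{\Omega'\Omega'}\|\big)\big(1+\|G_{\Omega'\Omega'}\|(3+\|H_{\Omega'\Omega'}\|)\big).
\]

The pair $(W,H_{\Omega'\Omega'})$ is independent of $\widetilde H$. By \eqref{norm}, \eqref{apriori} and H\"older's inequality, $\E[\Xi^{2s}\mid\widetilde H]\le C$. The matrix $G^\circ$ is also independent of $\widetilde H$. Lemma \ref{initial}, \eqref{apriori} and the Cauchy--Schwarz inequality give
\[
\E\|G^\circ_{x,\partial}\|^{2s}\le CN^{-2}+C\ell^{-5d/2}.
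\]
Applying Cauchy--Schwarz conditionally on $\widetilde H$, we find
\[
\E\|G_{xy}\|^s\le C\ell^{-5d/4}\sum_{a\in\Omega'}\E\|G_{ay}\|^s\le\frac12\max_{|a-x|\le\ell+1}\E\|G_{ay}\|^s .
\]
Iterating this inequality and finishing with Step 1 yields
\begin{equation}\label{fm}
\E\|G(E)_{xy}\|^s\le C\,2^{-|x-y|/(\ell+1)},\qquad E\in\cI,\quad x,y\in\Lambda .
\end{equation}

\medskip
\noindent\emph{Step 3: eigenvectors.}
This is the usual spectral averaging argument \cite[Chapter 7]{AW}; we include it to track the dependence on $N$. Fix coordinates $i$ and $j$ at the sites $x$ and $y$, and let $p$ be the density of $H_{ii}$. The quantities
\[
v(E)=H_{ii}-1/G(E)_{ii},\qquad \beta(E)=G(E)_{ji}/G(E)_{ii}
\]
do not depend on $H_{ii}$. For almost every $E$, the value $H_{ii}=v(E)$ is the unique one making $E$ an eigenvalue, and the eigenvector then satisfies $\psi_j/\psi_i=\beta(E)$. Since $\partial\lambda_k/\partial H_{ii}=|\psi_{k,i}|^2$, a change of variables gives
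\[
\E\sum_{\lambda_k\in I}|\psi_{k,i}|^{2-s}|\psi_{k,j}|^s=\int_I\E\big[p(v(E))\,|\beta(E)|^s\big]\,\dd E .
\]

On the other hand, $G(E)_{ji}=\beta/(H_{ii}-v)$. So the average of $|G(E)_{ji}|^s$ over $H_{ii}$ is at least $\frac12|\beta|^s(1+|v|)^{-s}$. As $p(v)(1+|v|)\le C\sqrt N$, the last display is at most $C\sqrt N\int_I\E|G(E)_{ji}|^s\,\dd E$. The same holds with $i$ and $j$ exchanged. Cauchy--Schwarz and \eqref{fm} then give
\[
\E\sum_{\lambda_k\in I}|\psi_{k,i}||\psi_{k,j}|\le C\sqrt N\,|I|\,2^{-|x-y|/(\ell+1)}.
\]
Summing over the $N^2$ pairs $(i,j)$ proves (1).

For (2), note that $\|H\|\le\varphi$ with probability at least $1-e^{-c\varphi^2}$, by \eqref{norm}. Apply Markov's inequality to \eqref{correlator} with $I=\cI\cap[-\varphi,\varphi]$, and take a union bound over $x,y$. With probability at least $1-e^{-c\varphi^2}$, we get
\[
\|\psi_k(x)\|\,\|\psi_k(y)\|\le\exp\big(\varphi^2/2-c|x-y|/(\log N)^2\big)
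\]
for all $x,y$ and all $\lambda_k\in\cI$. Now choose $x_k$ with $\|\psi_k(x_k)\|\ge n^{-1/2}$.

For (3), the norms of the blocks of the operator on $\Z^d$ almost surely grow at most logarithmically. So the operator is essentially self-adjoint on finitely supported vectors, and it is the strong resolvent limit of the periodic models. Let $I\subset\cI$ be a bounded open interval. By Fatou's lemma, the right side of \eqref{correlator} bounds $\E\sup_F\|F(H)_{xy}\|$, where the supremum runs over continuous $F$ supported in $I$ with $|F|\le1$. This is exponential dynamical localization in $I$, which implies pure point spectrum there by the RAGE theorem \cite[Chapter 7]{AW}. \qed

\subsection{Proof of Lemma \ref{initial}}

From now on $L=2\ell+1$, so $n\le C(\log N)^{2d}$. Let $f_a=-|a|$. This function is integer valued, and $|f_a-f_b|\le1$ for $a\sim b$. We have
\begin{equation}\label{weight}
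\|G(E)_{0,\partial}\|\le e^{-\ell}\,\|e^fG(E)e^{-f}\| .
\end{equation}
By \eqref{norm}, $\|e^fHe^{-f}\|\le3$ with probability at least $1-e^{-cN}$. This settles the case $|E|>5$.

For $|E|\le5$, set $u=3\log N$ and $K=u^{10}$. By continuity, we can choose $\eta\in(0,1)$ such that
\begin{equation}\label{etachoice}
N\eta\rho=K,\qquad\text{where }\rho=\im m(z),\quad z=E+\ii\eta .
\end{equation}
Then $\eta\ge1/N$, and $R\le1/\mu$ gives $N\rho^2/R\ge K$. So Lemma \ref{locallaw} applies. Moreover, Lemma \ref{determ} gives $\rho^2\le C\kappa_E+CK/(N\rho)$, and hence
\begin{equation}\label{rhosigma}
Ng^2\rho^2\le CK\sigma(E).
\end{equation}
The next two lemmas, stated in this setting, are proved in Section \ref{sec:two}.

\begin{lemma}[Two-resolvent estimate]\label{tilt}
Let $Y=e^fG(z)e^{-f}-G(z)$. For $0<\theta\le1$,
\[
\P\big(\eta\|Y\|_{\HS}\ge\theta\big)\le Cn\,Ng^2\rho^2\,\theta^{-2}+e^{-cu^2}.
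\]
\end{lemma}

\begin{lemma}[Wegner estimate at the local density]\label{wegner}
For $0<\theta\le1/4$,
\[
\P\big(\operatorname{dist}(E,\operatorname{spec}H)\le\theta\eta\big)\le Cn^3K^2\theta .
\]
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{initial}]
Take $\theta=(\log N)^{-C_1/3}$, so that $\sigma(E)\le\theta^3$. By the two lemmas and \eqref{rhosigma}, the inequalities
\[
\eta\|Y\|\le\theta,\qquad \operatorname{dist}(E,\operatorname{spec}H)\ge4\theta\eta
\]
hold except with probability $Cn^3K^2\theta+e^{-cu^2}$. This is at most $\ell^{-5d}$ if $C_1$ is large enough.

Assume both inequalities, and let $A=(H-E)G(z)=I+\ii\eta G(z)$. Then $\|A^{-1}\|\le1+(4\theta)^{-1}\le(2\theta)^{-1}$. Hence $e^fAe^{-f}=A+\ii\eta Y$ has an inverse of norm at most $1/\theta$. Since $G(E)=A^{-1}G(z)$,
\[
\|e^fG(E)e^{-f}\|\le\theta^{-1}\|G(z)+Y\|\le\frac2{\theta\eta}\le N^2 .
\]
Now apply \eqref{weight}.
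\end{proof}

\subsection{Proof of Lemmas \ref{tilt} and \ref{wegner}}\label{sec:two}

\begin{proof}[\bf Proof of Lemma \ref{tilt}]
Let $Y_t=e^fG_te^{-f}-G_t$ and $w_{ab}=(e^{f_a-f_b}-1)^2$. Put
\[
\Phi_t=\sum_{a,b}w_{ab}T_{ab}=N^{-1}\|Y_t\|_{\HS}^2,\qquad Z_t=\eta_t^2\|Y_t\|_{\HS}^2=N\rho^2\tau^2\Phi_t .
\]
Then $Z_0=0$. With $\e=u^{-5}$, let $\zeta'$ be the infimum of the times at which $Z_t\ge\theta^2$ or $\|\delta\|_\infty>\e\rho$, and let $\zeta'=1$ if there are none. We estimate the drift of $\Phi$ for $t\le\zeta'$, using \eqref{dT}.

The drift of $Y_t$ is $Y_t(S\delta)G+G(S\delta)Y_t+Y_t(S\delta)Y_t$. Since $\|Y_t\|\le1/\eta_t$, we obtain
\[
\Big|\sum_{a,b}w_{ab}J_{ab}\Big|\le6\e\Phi/\tau .
\]
Because $f$ is integer valued, every nonzero $w_{ab}$ is at least $1/4$. Also $w_{xy}\le C$ whenever $S_{xy}\ne0$. For such $x,y$, it follows that
\[
w_{ab}\le w_{ax}+w_{xy}+w_{yb}+C(w_{ax}w_{xy}+w_{xy}w_{yb}+w_{ax}w_{yb}).
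\]
Indeed, equality holds if at most one of $w_{ax},w_{xy},w_{yb}$ is nonzero. Otherwise, $w_{ab}$ is at most $C$ times the product of the nonzero ones.

Multiply this inequality by $T_{ax}S_{xy}T_{yb}$ and sum over all indices. We have $r_a\le(1+\e)/\tau$, and the row and column sums of $(S_{xy}w_{xy})$ are at most $Cg^2$. Hence
\[
\sum_{a,b}w_{ab}(TST)_{ab}\le\frac{2(1+\e)}\tau\Phi+\frac{Cng^2}{\tau^2}+\frac{Cg^2}\tau\Phi+C\Phi^2 .
\]
Here $g^2\le\e$, and $\tau\Phi\le(N\rho^2\mu)^{-1}=K^{-1}\le\e$.

In the drift of $Z$, the leading term $2\Phi/\tau$ cancels against the derivative of $\tau^2$. The remaining drift is at most $C\e Z/\tau+CnNg^2\rho^2$. Since $\e u\le1$, Gr\"onwall's inequality and \eqref{integrals} give
\[
\E Z_{\zeta'}\le CnNg^2\rho^2 .
\]
On the event of Lemma \ref{locallaw}, the inequality $Z_1\ge\theta^2$ implies $Z_{\zeta'}\ge\theta^2$. Markov's inequality completes the proof.
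\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{wegner}]
We integrate by parts along a vector field that moves the eigenvalues near $E$. Write $G=G(z)$ and set
\[
\cM=\tr\im G,\qquad Z=\eta\im G,\qquad \widehat Z=\sum_a\Pi_aZ\Pi_a .
\]
Then $0\le Z\le1$, and $Z/n\le\widehat Z\le1$, the lower bound following from Cauchy--Schwarz. The interval $[E-\eta,E+\eta]$ contains at most $2\eta\cM$ eigenvalues. Lemma \ref{locallaw} and the trivial bound $\cM\le nN/\eta$ give
\begin{equation}\label{Mmoment}
\E\cM^2\le C(nN\rho)^2 .
\end{equation}

Write $H=\sum_\alpha\xi_\alpha B_\alpha$. Define $X_\alpha=N\tr(B_\alpha Z)$ if $B_\alpha$ lies in a diagonal block, and $X_\alpha=0$ otherwise. Then $\sum_\alpha X_\alpha B_\alpha=S_{00}\widehat Z$. By \eqref{basis2} and Ward's identity,
\[
\|X\|^2\le N\|Z\|_{\HS}^2\le N\eta\cM,\qquad
\|DX\|_{\HS}^2\le N\eta^2\sum_\alpha\|GB_\alpha G\|_{\HS}^2\le\eta^2\|G\|_{\HS}^4=\cM^2 .
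\]
Since $\eta\le C\rho$, Lemma \ref{div}(1) and \eqref{Mmoment} give $\E(\partial^*X)^2\le C(nN\rho)^2$.

Choose a smooth function $\chi$ supported in $[E-\eta,E+\eta]$ such that $|\chi|\le2\theta\eta$ and $\chi'\ge-C\theta$ everywhere, and $\chi'=1$ on $[E-\theta\eta,E+\theta\eta]$. Let $F=\tr\chi(H)$, so that $|F|\le4\theta\eta^2\cM$. Let $\nu$ be the number of eigenvalues in the smaller interval. Their eigenvectors satisfy $\avg{\psi_k,\widehat Z\psi_k}\ge(2n)^{-1}$. Therefore
\[
X\cdot\nabla F=S_{00}\sum_k\chi'(\lambda_k)\avg{\psi_k,\widehat Z\psi_k}\ge\frac\nu{4n}-C\theta\eta\cM .
\]
Take expectations and use $\E[X\cdot\nabla F]=\E[F\,\partial^*X]$. By Cauchy--Schwarz and \eqref{etachoice},
\[
\E\nu\le Cn\theta\big(\eta nN\rho+(\eta nN\rho)^2\big)\le Cn^3K^2\theta .\qedhere
\]
\end{proof}

\appendix
\section{Auxiliary estimates}\label{sec:app}

\subsection{Deterministic estimates}

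\begin{lemma}\label{determ}
Let $|E|\le5$ and $0<\eta\le1$, and recall \eqref{params}.
\begin{enumerate}
\item We have $|m|^2=(1+\mu)^{-1}$ and $1+\mu\le49$. Moreover, $|1-tm^2|\ge\max\{\rho,\mu/49\}$ for $t\in[0,1]$.
\item We have $\rho\le C\sqrt{\kappa_E+\eta}$. If $|E|\le2$, then also $\rho\ge c\sqrt{\kappa_E+\eta}$.
\item We have $(\mu+2dg^2)^{-1}\le R\le\min\{\mu^{-1},\,(n\mu)^{-1}+Cg^{-2}\log L\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The imaginary part of $z+m=-1/m$ gives the formula for $|m|^2$. It follows that $1+\mu=|z+m|^2\le49$ and $|1-tm^2|\ge1-|m|^2\ge\mu/49$. If $\re m^2\le0$, then $|1-tm^2|\ge1\ge\rho$. Otherwise $|\re m|\ge|m|/\sqrt2$, and the distance from $1$ to the line $\R m^2$ is $2\rho|\re m|/|m|^2\ge\rho$.

Part (2) is the standard square-root behavior of the semicircle law \cite[Lemma 6.2]{EY}.

For (3), the Fourier transform gives $R=n^{-1}\sum_p(\mu+g^2\omega(p))^{-1}$, where $\omega(p)=2\sum_i(1-\cos p_i)$. The lower bound is Jensen's inequality. The upper bounds follow from $\omega\ge0$ and from $n^{-1}\sum_{p\ne0}\omega(p)^{-1}\le C\log L$, which holds for $d\ge2$.
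\end{proof}

\subsection{Probabilistic estimates}

The first lemma is a continuous-time form of the matrix Freedman inequality \cite{Tro}.

\begin{lemma}\label{mart}
Let $\dd M_t=\sum_\alpha A_\alpha(t)\,\dd\xi_\alpha(t)$ and $M_0=0$, with adapted $k\times k$ matrices $A_\alpha$. Suppose that $\sum_\alpha A_\alpha A_\alpha^*$ and $\sum_\alpha A_\alpha^*A_\alpha$ are at most $v(t)I$, where $v$ is deterministic and $\int_0^1v\le V$. Then
\[
\P\Big(\sup_{t\le1}\|M_t\|\ge y\Big)\le2k\,e^{-y^2/(2V)} .
\]
\end{lemma}

\begin{proof}
Let $Z_t$ be the $2k\times2k$ Hermitian dilation of $M_t$, whose largest eigenvalue is $\|M_t\|$. For Hermitian $A$, the second derivative of $\tr e^{\theta Z}$ in the direction $A$ is at most $\theta^2\tr(e^{\theta Z}A^2)$, because $(e^a-e^b)/(a-b)\le(e^a+e^b)/2$. Hence $\exp(-\frac{\theta^2}2\int_0^tv)\tr e^{\theta Z_t}$ is a nonnegative supermartingale. Apply the maximal inequality with $\theta=y/V$.
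\end{proof}

For a standard Gaussian vector $\xi$ and a vector field $X$, write $\partial^*X=\xi\cdot X-\operatorname{div}X$. Part (2) below uses the Gaussian change of variables formula, as in \cite{Ram}.

\begin{lemma}\label{div}
Let $X:\R^k\to\R^k$ be smooth, with $X$ and $DX$ bounded.
\begin{enumerate}
\item We have $\E(\partial^*X)^2\le\E\|X\|^2+\E\|DX\|_{\HS}^2$.
\item If $\|X\|\le1$ and $\|DX\|_{\HS}\le1/2$ everywhere, then $\E\exp(\partial^*X)\le e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two integrations by parts give $\E(\partial^*X)^2=\E\|X\|^2+\E\tr[(DX)^2]$, which proves (1). For (2), the map $\xi\mapsto\xi-X(\xi)$ is a diffeomorphism of $\R^k$, so
\[
\E\big[\det(I-DX)\exp(\xi\cdot X-\|X\|^2/2)\big]=1 .
\]
The power series of the logarithm gives $\log\det(I-DX)\ge-\operatorname{div}X-1/4$, and the claim follows.
\end{proof}

\end{document}
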